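\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsfonts,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\def\C{\mathbb{C}}
\def\Av{\mathbb{E}}
\def\CP{{\cal P}}
\def\CT{{\cal T}}
\def\CH{{\cal H}}
\def\tr{{\rm tr}\,}
\def\rk{{\rm rk}\,}
\def\wt{{\rm wt}}
\def\id{{\rm id}}
\def\Ex{{\rm ext}}
\def\maxDen{{\rm max.Den}}
\def\ra{\rightarrow}

\begin{document}

\title{Criteria for an enveloping algebra to have a classical quotient ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
It is an old problem to describe the Lie algebras whose universal enveloping algebra has a classical quotient ring. We solve it in characteristic zero.

\medskip

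{\bf Theorem (The First Criterion)}. {\em Let $\fg$ be a Lie algebra over a field of characteristic zero. Then $U(\fg )$ is an Ore domain iff $\fg$ is amenable.}

\medskip

This is the Lie counterpart of the theorem of Bartholdi and Kielak on group algebras. The Second Criterion says that these are also the Lie algebras whose smash products preserve the class of semiprime left Goldie algebras, and it finds the maximal left denominator sets of such smash products. It follows that the Ore property of $U(\fg )$ passes to quotients and extensions of Lie algebras, and that $\fg$ is amenable whenever $U(\fg )$ is Noetherian.

$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Preliminaries.
\item Large expansion (via long commutators).
\item The local equations (via random words).
\item From local to global (via extractors).
\item The First Criterion (via amenability).
\item The Second Criterion (via the maximal left denominator sets).
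\end{enumerate}
\end{abstract}

\section{Introduction}

The following conventions hold throughout:
\begin{itemize}
\item $K$ is a field of characteristic zero, $\fg$ is a Lie algebra over $K$ of arbitrary dimension, $U=U(\fg )$ is its enveloping algebra and $\Delta : U\ra U\otimes U$ is the comultiplication;
\item $|F|$ is the dimension of a vector space $F$, and $VF$ is the span of all products $vf$ with $v\in V$ and $f\in F$;
\item $\# Y$ is the cardinality of a finite set $Y$, $\Av_y$ is the average over $y\in Y$, and $[p]:=\{ 1,\ldots ,p\}$;
\item an algebra $A$ is {\em amenable} if, for each finite dimensional $V\subseteq A$ and each $\varepsilon >0$, there is a finite dimensional $0\neq F\subseteq A$ with $|F+VF|\leq (1+\varepsilon )|F|$. The Lie algebra $\fg$ is {\em amenable} if $U(\fg )$ is so (by Theorem \ref{Barth}, this agrees with the definition in \cite{Bar}).
\end{itemize}

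{\bf Two criteria for an enveloping algebra to have a quotient ring}. The algebra $U(\fg )$ is a domain. So it has a left quotient ring iff it has a semisimple left quotient ring iff it is an Ore domain. This holds if $\fg$ is finite dimensional and fails if $\fg$ is free of rank two. The problem of describing all $\fg$ for which it holds goes back at least to the Dniester Notebook \cite{Dn}. Our main result is the answer in characteristic zero.

\begin{itemize}
\item ({\bf Theorem \ref{First}, The First Criterion}) {\em $U(\fg )$ has a left quotient ring iff $\fg$ is amenable.}
\end{itemize}

The `if' part is a well-known dimension count. The new part is `only if'. It turns the Ore condition into a quantitative property, which can then be carried over to other rings.

\begin{itemize}
\item ({\bf Theorem \ref{Second}, The Second Criterion}) {\em $U(\fg )$ has a left quotient ring iff the smash product $R\# U(\fg )$ has a semisimple left quotient ring for every semiprime left Goldie algebra $R$ on which $\fg$ acts by derivations. The maximal left denominator sets of $R\# U(\fg )$ and of $R$ then correspond bijectively.}
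\item ({\bf Corollary \ref{Cor1}}) {\em For an ideal $\fn$ of $\fg$, the domain $U(\fg )$ is Ore iff both $U(\fn )$ and $U(\fg /\fn )$ are Ore. If $U(\fg )$ is Noetherian then $\fg$ is amenable.}
\end{itemize}

Bavula \cite{Bav} decides the existence of a quotient ring by means of a {\em finite} family of local objects, each of which may have a large kernel, but whose kernels meet in zero. In the Second Criterion these objects are the localizations at the maximal left denominator sets, and the theorems of \cite{Bav} are applied directly. The proof of the First Criterion has a similar shape, but the local objects are linear equations over $U$. For a non-amenable $\fg$ we build a system with fewer equations than unknowns and no nonzero solution. An Ore domain admits no such system.

Section \ref{PRE} gathers the results that we quote. In Section \ref{EXP}, we show that a non-amenable Lie algebra has subspaces $V$ which expand by a fixed positive power of $\log |V|$. In Section \ref{LOC}, a single equation whose coefficients are products of elements of $V$ is analysed. Section \ref{GLOB} shows how to combine the information given by many equations. The two criteria are proved in Sections \ref{FIRST} and \ref{SECOND}.

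\medskip

{\bf Earlier results on group algebras and enveloping algebras}. Tamari \cite{Ta} proved that $U(\fg )$ is an Ore domain if $|\fg |<\infty$. Counting dimensions gives the same conclusion if $\fg$ has subexponential growth, by the work of Smith \cite{Sm}, and more generally for all amenable domains, see Elek \cite{El}. For group algebras without zero divisors the converse is the theorem of Bartholdi and Kielak \cite{BK}. Amenable Lie algebras were recently studied by Bartholdi \cite{Bar}.

The proof in \cite{BK} works with the support of an element of a group algebra, and looks at points that lie in just one of several translates of it. Elements of $U(\fg )$ have no such supports. In their place we use pairs of subspaces $(A,B)$ with $\Delta (x)\in A\otimes U+U\otimes B$, as in the theory of noncommutative rank \cite{FR}. Several other ideas are borrowed. Lemma \ref{Plun} adapts Petridis' proof of the Pl\"{u}nnecke inequalities \cite{Pe}. Bounding a rank by scaling and a second moment, as in Lemma \ref{Letters}, is the method of \cite{BDWY}. Combining an uncertainty principle \cite{DS} with a randomness extractor, as in Section \ref{GLOB}, is an idea of Indyk \cite{In}; see \cite{BFW} for a quantum version. The last two tools need Hermitian forms, and we do not settle the case of positive characteristic.

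\section{Preliminaries}\label{PRE}

Here we reduce the problem to the complex field and state the known theorems on which the proofs rest.

\medskip

{\bf Amenability and the Ore condition}. The antipode is an anti-automorphism of $U$, so the left and right Ore conditions for $U$ are equivalent. Over an Ore domain, a system $\sum_j a_{ij}x_j=0$ with fewer equations than unknowns has a nonzero solution: solve it in the division ring of fractions and clear denominators on the right.

A finite dimensional subspace $V\subseteq \fg$ is called {\em $C$-expanding} if $|F+VF|\geq C|F|$ for all finite dimensional $F\subseteq U$.

\begin{lemma}\label{Red}
Suppose that $\fg$ is not amenable and $U(\fg )$ is an Ore domain. Then there is a complex Lie algebra whose enveloping algebra is an Ore domain and which is generated by a $\lambda$-expanding subspace, for some $\lambda >1$.
\end{lemma}

{\it Proof}. For finite dimensional $V\subseteq \fg$ and $F\subseteq U$, the spaces $F_j:=(K+V)^jF$ satisfy $|F_{j+1}/F_j|\leq |V|\,|F_j/F_{j-1}|$. Every finite dimensional subspace of $U$ lies in some $(K+V)^j$. As $\fg$ is not amenable, it follows that some $V\subseteq \fg$ is $\lambda$-expanding with $\lambda >1$.

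Extend a basis of $V$ to a basis of the Lie algebra generated by $V$, using iterated brackets of the given basis elements. The structure constants generate a countable subfield $K_0$ of $K$. Let $V_0\subseteq \fh$ be the $K_0$-spans of the two bases, and let $U'$ be the enveloping algebra of $\fh$ over $K_0$. Then $V_0$ generates $\fh$ and is $\lambda$-expanding in $U'$. By the PBW Theorem, $U$ is a free left $U'$-module. Comparing coordinates in an equation $ax=by$ with $a,b\in U'$ shows that $U'$ is Ore. Embed $K_0$ in $\C$. We claim that $\fh \otimes_{K_0}\C$ is as required.

Let $A\subseteq \C$ be a finitely generated $K_0$-algebra and $Q$ be the division ring of fractions of $U'$. The domain $U'\otimes A$ has the Noetherian Ore localization $Q\otimes A$, so it is Ore. Hence $U'\otimes \C$ is Ore.

Let $F\subseteq U'\otimes \C$ have a basis $f_1,\ldots ,f_p$. Choose $A$ containing the coordinates of the $f_i$ and the inverse of a nonzero $p\times p$ minor of their coordinate matrix. Reduction modulo a maximal ideal of $A$ preserves $|F|$ and does not increase $|F+V_0F|$. So it is enough to prove the expansion inequality in $U'\otimes K_1$ for finite extensions $K_1/K_0$. By restriction of scalars, it is enough to prove it for $K_0$-subspaces $F$ of a free module $(U')^e$. Let $F^{(j)}\subseteq U'$ be the space of $j$-th coordinates of those elements of $F$ whose earlier coordinates vanish. Then $|F|=\sum_j|F^{(j)}|$ and $(F+V_0F)^{(j)}\supseteq F^{(j)}+V_0F^{(j)}$, and the inequality follows. $\Box$

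\medskip

The next two theorems are not needed for the First Criterion.

\begin{theorem}\label{Barth}
{\rm \cite{Bar}} If a cocommutative Hopf algebra is amenable then the subspaces $F$ in the definition of amenability can be chosen to be subcoalgebras. The class of amenable cocommutative Hopf algebras is closed under Hopf subalgebras, Hopf quotients and cleft extensions.
\end{theorem}

{\bf The maximal left denominator sets}. Write $\maxDen_l(R)$ for the set of maximal left denominator sets of a ring $R$, and $R^*$ for its group of units.

\begin{theorem}\label{Bavula}
{\rm \cite[Theorems 3.1 and 6.2]{Bav}}
\begin{enumerate}
\item Let $R$ have a semisimple left quotient ring $Q$. Then $\maxDen_l(R)=\{ S_1,\ldots ,S_p\}$ is finite, the rings $R_i:=S_i^{-1}R$ are simple Artinian, $S_i$ is the preimage of $R_i^*$ in $R$, and $R\subseteq Q\simeq \prod_iR_i$.
\item Let $S_1',\ldots ,S_p'$ be left denominator sets of a ring $T$ such that the rings $Q_i:=S_i'^{-1}T$ are simple Artinian and $T\ra \prod_iQ_i$ is injective. Then $T$ has a semisimple left quotient ring, and $\maxDen_l(T)$ consists of the preimages in $T$ of the groups $Q_i^*$.
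\end{enumerate}
\end{theorem}

{\bf Stable families of linear maps}. Let $f=(f_a)$ be a finite family of linear maps $E\ra F$ between finite dimensional complex spaces. For $E'\subseteq E$, put $fE':=\sum_af_aE'$. The family is {\em stable} if $fE=F\neq 0$ and $|fE'|/|E'|>|F|/|E|$ for all $0\neq E'\subsetneq E$. The following is King's theorem for the Kronecker quiver.

\begin{theorem}\label{King}
{\rm \cite[Section 6]{Ki}} If $f$ is stable and $w>0$, there are Hermitian inner products on $E$ and $F$ such that $\sum_af_a^*f_a=\frac{w}{|E|}\,\id_E$ and $\sum_af_af_a^*=\frac{w}{|F|}\,\id_F$.
\end{theorem}

The value of $w$ is adjusted by rescaling the inner product on $F$.

\begin{lemma}\label{Filt}
For any family $f$ there is a chain $0=E_0\subsetneq \cdots \subsetneq E_m=E$ such that the ratios $\mu_j:=|fE_j/fE_{j-1}|/|E_j/E_{j-1}|$ are non-decreasing and the induced family $E_j/E_{j-1}\ra fE_j/fE_{j-1}$ is stable whenever $\mu_j\neq 0$.
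\end{lemma}

{\it Proof}. Given $E_{j-1}\neq E$, choose $E_j$ with $\mu_j$ least and, subject to that, of least dimension. Stability is then clear. The ratio for the pair $E_{j-1}\subset E_{j+1}$ is at least $\mu_j$ and is a weighted mean of $\mu_j$ and $\mu_{j+1}$. Hence $\mu_{j+1}\geq \mu_j$. $\Box$

\medskip

{\bf Extractors}. De, Portmann, Vidick and Renner proved that Trevisan's extractor \cite{Tr} is quantum-proof. We need their extractor with seed length $O(\log n)$ for sources of $n$ bits with conditional min-entropy $n^{1/2}$, where the output has $n^{1/4}$ bits and the error is $1/4$. In terms of operators it gives the following.

\begin{theorem}\label{DPVR}
{\rm \cite[Section 5]{DPVR}} There is a constant $c$ such that, for every large integer $\ell$ and $n:=\ell^4$, there are a set $Y$ with $\# Y\leq \ell^c$ and a map $\Ex :\{ 0,1\}^n\times Y\ra \{ 0,1\}^\ell$ with the following property. Let $\rho_u$ $(u\in \{ 0,1\}^n)$ and $\omega$ be operators on a finite dimensional Hilbert space with $0\leq \rho_u\leq \omega$, $\sum_u\tr \rho_u=1$ and $\tr \omega \leq 2^{-\ell^2}$. Then, for any orthogonal projections $P_z$ $(z\in \{ 0,1\}^\ell )$,
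$$\sum_u\Av_y\,\tr (P_{\Ex (u,y)}\rho_u)\leq \sum_u\Av_z\,\tr (P_z\rho_u)+\frac14 .$$
\end{theorem}

\begin{corollary}\label{ExtCor}
If $0\leq \rho_u\leq \kappa \cdot \id$ for all $u$, and $w:=\sum_u\tr \rho_u$, then
$$\sum_u\Av_y\,\tr (P_{\Ex (u,y)}\rho_u)\leq \sum_u\Av_z\,\tr (P_z\rho_u)+\frac{w}{4}+2^{\ell^2+\ell }\kappa \,\Av_z\,\rk P_z .$$
\end{corollary}

{\it Proof}. Let $\Pi$ be the projection onto the sum of the images of the $P_z$, so that $\rk \Pi \leq 2^\ell \,\Av_z\,\rk P_z$. Replacing $\rho_u$ by $\Pi \rho_u\Pi$ changes neither of the two sums. Put $w':=\sum_u\tr (\Pi \rho_u\Pi )\leq w$. The left-hand side is at most $w'$, so we are done if $w'\leq 2^{\ell^2}\kappa \,\rk \Pi$. Otherwise apply Theorem \ref{DPVR} to the operators $\Pi \rho_u\Pi /w'$ and $\omega =\kappa \Pi /w'$. $\Box$

\section{Large expansion (via long commutators)}\label{EXP}

In a non-amenable group, the powers of a suitable finite set expand at an exponential rate. Powers of a subspace of $\fg$ do not lie in $\fg$. We show that commutators give a weaker expansion, which is still enough for our purpose. In Sections \ref{EXP}--\ref{GLOB}, $K=\C$.

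\begin{theorem}\label{Boost}
Let $\fg$ be generated by a $\lambda$-expanding subspace $V_0$, where $\lambda >1$. Then there is a constant $b$ such that, for arbitrarily large $C$, there is a $C$-expanding subspace $V\subseteq \fg$ with $\log_2|V|\leq C^b$.
\end{theorem}

Let $d_0:=\max (2,|V_0|)$, let $\fg_j$ be the span of the brackets of length at most $j$ in elements of $V_0$, and put
$$W_j:=\C +\fg_j,\qquad U_j:=W_1^{\,j}.$$
Then $[\fg_i,\fg_j]\subseteq \fg_{i+j}$, $W_j\subseteq U_j$ and $|\fg_j|\leq d_0^{j+1}$. Choose a basis of $\fg$ that contains a basis of each $\fg_j$. The {\em weight} of a basis element is the least $j$ such that it lies in $\fg_j$. Order the basis so that heavier elements come first. By the PBW Theorem, the ordered monomials $\mu$ of total weight $\wt (\mu )\leq j$ form a basis of $U_j$.

\begin{lemma}\label{Plun}
Suppose that $|W_{3m}F'|\leq C'|F'|$ for some finite dimensional $F'\neq 0$. Then there is a subspace $0\neq F\subseteq F'$ such that $|W_mXF|\leq 3C'|XF|$ for all subcoalgebras $X\subseteq U_m$.
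\end{lemma}

{\it Proof}. Put $\Phi (E):=\sum_{j=1}^{3m}|W_jE|$, and choose $0\neq F\subseteq F'$ with $\Phi (F)/|F|$ least. This ratio is at most $3mC'$, and so
\begin{equation}\label{marg}
\Phi (F)-\Phi (E)\leq 3mC'(|F|-|E|)\quad \mbox{for all } E\subseteq F.
\end{equation}

{\em Step 1: If $v\in \fg_j$ and $x\in X\cap U_e$ then $vx-xv\in \sum_{a=1}^e(X\cap U_{e-a})\fg_{j+a}$}. Write $\Delta (x)=\sum_\mu x_\mu \otimes \mu$, the sum being over the ordered monomials. Then $x_\mu \in X\cap U_{e-\wt (\mu )}$, and $x_\mu =x$ for $\mu =1$. We have $vx=\sum_\mu x_\mu (v\triangleleft \mu )$, where $\triangleleft$ is the right adjoint action. Finally, $v\triangleleft \mu \in \fg_{j+\wt (\mu )}$.

Choose a basis $x_1,\ldots ,x_p$ of $X$ such that each $X\cap U_e$ is spanned by an initial segment. Let $e_i\leq m$ be least with $x_i\in U_{e_i}$, and put $F_i:=\{ f\in F\,|\,x_if\in \sum_{l<i}x_lF\}$. Then $|XF|=\sum_i(|F|-|F_i|)$.

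{\em Step 2: For each integer $t$ with $2m<t\leq 3m$,}
$$|W_mXF|\leq \sum_{i=1}^p\big( |W_{t-e_i}F|-|W_{t-e_i}F_i|\big) .$$
Put $Y_i:=\sum_{l\leq i}x_lW_{t-e_l}F$. By Step 1,
$$vx_if\equiv x_ivf \pmod{Y_{i-1}}\quad \mbox{for all } v\in W_{t-e_i},\; f\in F.$$
In particular, $W_{t-e_i}x_iF\subseteq Y_i$, and so $W_mXF\subseteq Y_p$. If $f\in F_i$ then $vx_if\in \sum_{l<i}W_{t-e_l}x_lF\subseteq Y_{i-1}$, because $e_l\leq e_i$ for $l<i$. Hence $x_iW_{t-e_i}F_i\subseteq Y_{i-1}$. Therefore $|Y_i/Y_{i-1}|\leq |W_{t-e_i}F|-|W_{t-e_i}F_i|$, and Step 2 follows.

Adding the $m$ inequalities of Step 2 and using (\ref{marg}), we get
$$m|W_mXF|\leq \sum_i(\Phi (F)-\Phi (F_i))\leq 3mC'|XF|.\quad \Box$$

{\bf Proof of Theorem \ref{Boost}}. Let $s$ be a large integer, $M:=d_0^{2s+2}$, $m:=M^2$ and $V:=\fg_{3m}$. Let $L$ be the span of the ordered monomials of weight at most $M$ in the basis elements of $\fg_s$. It is a subcoalgebra, and $|L|\leq (M+1)^{\sqrt M}$ since $|\fg_s|\leq \sqrt M$. A monomial of weight at most $M$ has at most $q:=\lfloor M/s\rfloor$ factors of weight greater than $s$. Hence $U_M\subseteq W_M^{\,q}L$.

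Take any finite dimensional $F'\neq 0$, put $C':=|W_{3m}F'|/|F'|$, and let $F$ be given by Lemma \ref{Plun}. For $0\leq i<q$, the space $W_M^{\,i}L$ is a subcoalgebra of $U_m$. Applying the lemma $q$ times gives
$$\lambda^M|F|\leq |U_MF|\leq (3C')^{M/s}(M+1)^{\sqrt M}|F|.$$
For large $s$ we have $(M+1)^{\sqrt M}\leq \lambda^{M/2}$, and then $C'\geq C:=\lambda^{s/2}/3$. So $V$ is $C$-expanding. Finally, $\log_2|V|\leq (3d_0^{4s+4}+1)\log_2d_0\leq C^b$ for all large $s$, where $b$ depends only on $d_0$ and $\lambda$. $\Box$

\section{The local equations (via random words)}\label{LOC}

We now define a finite family of equations, each in $D$ unknowns, and find what one such equation says about the coproducts of its solutions (Theorem \ref{Local}).

Let $V\subseteq \fg$ be $C$-expanding, $C\geq 4$, with a basis $e_1,\ldots ,e_d$. Let $J$ be the power of $2$ with $2d^2<J\leq 4d^2$, and let $\zeta$ be a primitive $J$-th root of unity. The {\em letters} are the $J^2$ elements
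$$\sum_{a=1}^d\zeta^{sa+ta^2}e_a\in V,\qquad s,t\in \mathbb{Z}/J\mathbb{Z},$$
counted with multiplicity. Fix an integer $k\geq 1$, and put $r:=2^k$ and $D:=r^k=2^{k^2}$. Let $\CT$ be the set of all arrays of letters $\tau =(v_{p,a})_{p\in [k],\,a\in [r]}$, so that $\# \CT =J^{2kr}$. Identify $[D]$ with $[r]^k$. For $\tau \in \CT$ and $i=(i_1,\ldots ,i_k)\in [D]$, put
$$w_i=w_i(\tau ):=v_{k,i_k}\cdots v_{2,i_2}v_{1,i_1}\in U.$$

{\it Definition}. A pair $(A,B)$ of finite dimensional subspaces of $U$ {\em covers} an element $x\in U$ if $\Delta (x)\in A\otimes U+U\otimes B$.

\begin{theorem}\label{Local}
Let $(A_s,B_s)$, $s=0,\ldots ,k$, be pairs of subspaces of $U$ with $|A_s|\leq r^s\alpha$ and $|B_s|\leq r^{-s}\beta$. Then there are subspaces $N_\tau \subseteq A_0^D$ and $B_\tau \subseteq U$, $\tau \in \CT$, with the following properties.
\begin{enumerate}
\item $\Av_\tau |N_\tau |\leq 8\cdot 4^kD\alpha /C$ and $|B_\tau |\leq 2^k\beta$.
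\item Let $x_1,\ldots ,x_D\in U$ be covered by every pair $(A_s,B_s)$, and let $\sum_iw_i(\tau )x_i=0$. Then $\big( (\id \otimes \varphi )\Delta (x_i)\big)_{i\in [D]}\in N_\tau$ for every linear form $\varphi$ on $U$ that vanishes on $B_\tau$.
\end{enumerate}
\end{theorem}

The proof needs a lemma on a single letter.

\begin{lemma}\label{Letters}
For all finite dimensional subspaces $E,G\subseteq U$,
$$\Av_v\,\big| \{ \xi \in E\,|\,v\xi \in G\}\big| \leq \frac4C\,(|E|+|G|),$$
where $v$ runs through the letters.
\end{lemma}

{\it Proof}. Apply Lemma \ref{Filt} to the maps $f_a:E\ra (VE+G)/G$ given by left multiplication by $e_a$. The dimension in question is that of the kernel of the map induced by $v$. It is at most the sum of the dimensions of the kernels on the factors $E_j/E_{j-1}$.

Let $E'$ be the last $E_j$ with $\mu_j\leq C/2$, or $E'=0$ if there is none. Then
$$C|E'|\leq |E'+VE'|\leq |E'|+|G|+\tfrac C2|E'|.$$
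So the factors inside $E'$ contribute at most $|E'|\leq 4|G|/C$.

Consider one of the remaining factors, of dimension $e$ and ratio $\mu >C/2$, and denote the induced maps again by $f_a$. By Theorem \ref{King}, we may assume that $\sum f_a^*f_a=\id$ and $\sum f_af_a^*=\mu^{-1}\id$. For a letter $v=\sum z_ae_a$, put $T:=(\sum z_af_a)^*(\sum z_af_a)$. Then $\Av_v\,\tr T=e$. The average of $\overline{z}_az_{a'}\overline{z}_bz_{b'}$ vanishes unless $a+b=a'+b'$ and $a^2+b^2=a'^2+b'^2$, that is, unless $(a',b')$ is $(a,b)$ or $(b,a)$. Hence
$$\Av_v\,\tr T^2\leq \tr \Big( \sum f_a^*f_a\Big)^2+\tr \Big( \sum f_af_a^*\Big)^2=e(1+\mu^{-1}).$$
By the Cauchy--Schwarz inequality, $e^2\leq \Av_v\,\rk T\cdot \Av_v\,\tr T^2$. So the kernel has average dimension at most $e/(1+\mu )\leq 2e/C$. Summing over the factors completes the proof. $\Box$

\medskip

{\bf Proof of Theorem \ref{Local}}. For $S\subseteq [k]$, let $w_{i,S}$ be the subword of $w_i$ formed by the letters $v_{p,i_p}$ with $p\in S$. Let $H_S$ be the span of all the $w_{i,S}$, so that $|H_S|\leq r^{\# S}$. Write $S^c:=[k]\setminus S$. For $0\leq p\leq k$, put
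$$Z_p:=\sum_{S\subsetneq [p]}H_SA_{p-\# S},\qquad M_p:=H_{[p]}A_0+Z_p .$$
Thus $Z_0=0$, $M_0=A_0$ and $|M_p|\leq 2^pr^p\alpha$. Define
$$N_\tau :=\Big\{ (\xi_i)\in A_0^D\,\Big|\,\sum_iw_i\xi_i\in Z_k\Big\} ,\qquad B_\tau :=\sum_{S\subseteq [k]}H_{S^c}B_{k-\# S}.$$

1. The bound for $|B_\tau |$ is clear. Put $m_p:=|M_p/Z_p|$. Then $|N_\tau |=r^km_0-m_k$. For $p\geq 1$, the space $G_p:=\sum_{S\subseteq [p-1]}H_SA_{p-\# S}$ has dimension at most $2^{p-1}r^p\alpha$, and
$$M_p=\sum_av_{p,a}M_{p-1}+G_p,\qquad Z_p=\sum_av_{p,a}Z_{p-1}+G_p .$$
Let $I_p$ be the kernel of the map $M_{p-1}^r\ra U/G_p$, $(\xi_a)\mapsto \sum_av_{p,a}\xi_a$. Then $M_p/Z_p\simeq M_{p-1}^r/(Z_{p-1}^r+I_p)$, and so $m_p\geq rm_{p-1}-|I_p|$. Moreover,
$$|I_p|=\sum_{a=1}^r\Big| \Big\{ \xi \in M_{p-1}\,\Big|\,v_{p,a}\xi \in G_p+\sum_{a'<a}v_{p,a'}M_{p-1}\Big\}\Big| .$$
The spaces $M_{p-1}$ and $G_p$ depend only on the letters $v_{p',a'}$ with $p'<p$. We may therefore average the $a$-th summand over $v_{p,a}$ by Lemma \ref{Letters}, keeping the other letters fixed. As $r|M_{p-1}|+|G_p|\leq 2^pr^p\alpha$, this gives $\Av_\tau |I_p|\leq \frac{4r}{C}2^pr^p\alpha$. Hence
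$$\Av_\tau |N_\tau |\leq \sum_{p=1}^kr^{k-p}\,\Av_\tau |I_p|\leq \frac{8r2^k}{C}D\alpha =\frac{8\cdot 4^k}{C}D\alpha .$$

2. The letters are primitive elements of $U$. So, applying $\Delta$ to the equation, we get
$$\sum_{S\subseteq [k]}\ \sum_i(w_{i,S}\otimes w_{i,S^c})\Delta (x_i)=0 .$$
The term indexed by $S$ lies in $H_SA_s\otimes U+U\otimes H_{S^c}B_s$, where $s=k-\# S$. If $S\neq [k]$ then $\id \otimes \varphi$ maps it into $Z_k$. The term indexed by $[k]$ is mapped to $\sum_iw_i\xi_i$, where $\xi_i:=(\id \otimes \varphi )\Delta (x_i)$. Since $B_0\subseteq B_\tau$, we have $\xi_i\in A_0$. Hence $(\xi_i)\in N_\tau$. $\Box$

\section{From local to global (via extractors)}\label{GLOB}

Theorem \ref{Local} produces subspaces that depend on $\tau$. The result of this section replaces them by a single pair of subspaces, at the price of an absolute constant. It is a statement of linear algebra.

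Let $\CP$ be the set of the $D^2$ unitary matrices $\theta_1^a\theta_2^b$, $0\leq a,b<D$, where $\theta_1$ is the cyclic shift of $\C^D$ and $\theta_2$ is the diagonal matrix of the successive powers of a primitive $D$-th root of unity. They act on $F^D=\C^D\otimes F$ for any space $F$. For a Hilbert space $F$ and an operator $\rho =(\rho_{ij})$ on $F^D$, orthogonality of characters gives
\begin{equation}\label{twirl}
\Av_{\pi \in \CP }\,\pi \rho \pi^*=D^{-1}\,\id \otimes \sum_i\rho_{ii}.
\end{equation}
The cardinality of $\CT \times \CP$ is a power of two, say $2^\ell$. Identify $\CT \times \CP$ with $\{ 0,1\}^\ell$, and note that $D^2\leq 2^\ell$. We assume that $\ell \geq 4$ and that $\ell$ is large enough for Theorem \ref{DPVR}, from which we take $n=\ell^4$, $Y$ and $\Ex$. The Fourier transform of a function $X$ from $\{ 0,1\}^n$ to a complex vector space is
$$\widehat X(u)=(\CH X)(u):=2^{-n/2}\sum_{u'}(-1)^{u\cdot u'}X(u').$$

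\begin{theorem}\label{Global}
Let $E$ and $F$ be finite dimensional complex spaces, let $X(u)=(X_i(u))_{i\in [D]}:E\ra F^D$ be linear maps for $u\in \{ 0,1\}^n$, and let $1\leq \sigma \leq D^3$. Suppose that subspaces $E_\tau \subseteq E$ and $N_\tau \subseteq F^D$, $\tau \in \CT$, satisfy
\begin{equation}\label{hyp}
\pi X(u)E_\tau \subseteq N_\tau \quad \mbox{and}\quad \pi \widehat X(u)E_\tau \subseteq N_\tau \quad \mbox{whenever } (\tau ,\pi )=\Ex (u,y)\mbox{ for some } y\in Y.
\end{equation}
Then there are subspaces $E'\subseteq E$ and $A\subseteq F$ such that $X_i(u)E'\subseteq A$ for all $i$ and $u$, and
$$\sigma |A|+|E/E'|\leq 128\,\Av_\tau \Big( \frac{\sigma }{D}|N_\tau |+|E/E_\tau |\Big) .$$
\end{theorem}

{\it Proof}. Apply Lemma \ref{Filt} to the family $f$ of all the maps $X_i(u)$. Choose complements $E^{(j)}$ to $E_{j-1}$ in $E_j$ and $F^{(j)}$ to $fE_{j-1}$ in $fE_j$, and a complement $F^{(m+1)}$ to $fE$ in $F$. Let $E'$ be the last $E_j$ with $\sigma \mu_j\leq 1$, or $E'=0$ if there is none, and let $A:=fE'$. As the $\mu_j$ are non-decreasing,
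$$R:=\sigma |A|+|E/E'|=\sum_{j=1}^mR_j,\qquad \mbox{where } R_j:=\min (\sigma |F^{(j)}|,|E^{(j)}|).$$
It remains to bound the number $R$, and we may assume that $R>0$.

{\em Step 1: We may assume that $E$ and $F$ are Hilbert spaces and that}
\begin{equation}\label{norm}
\sum_uX(u)^*X(u)\leq \id ,\qquad \sum_{u,i}X_i(u)X_i(u)^*\leq \sigma \,\id ,\qquad \sum_u\tr X(u)^*X(u)=R.
\end{equation}
For $\varepsilon >0$, let $h_\varepsilon$ act on $E^{(j)}$ as $\varepsilon^j$ and let $g_\varepsilon$ act on $F^{(j)}$ as $\varepsilon^{-j}$. The maps $g_\varepsilon X_i(u)h_\varepsilon$ and the subspaces $h_\varepsilon^{-1}E_\tau$ and $(\id \otimes g_\varepsilon )N_\tau$ satisfy (\ref{hyp}). The $X_i(u)$ are block triangular, so the new maps tend to their block diagonal parts as $\varepsilon \ra 0$. Along a subsequence, the subspaces converge in the respective Grassmannians. Condition (\ref{hyp}) is closed. So, without changing $|E_\tau |$ or $|N_\tau |$, we may assume that the maps are block diagonal. If $F^{(j)}=0$ then $R_j=0$ and the $j$-th block is zero. To each of the other blocks apply Theorem \ref{King} with $w=R_j$, and make distinct blocks orthogonal. This gives (\ref{norm}).

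Put $\rho :=\sum_uX(u)X(u)^*$. By (\ref{twirl}) and (\ref{norm}),
\begin{equation}\label{rho}
\Av_\pi \,\pi \rho \pi^*\leq \frac{\sigma }{D}\,\id ,\quad \mbox{and hence}\quad \rho \leq D\sigma \,\id ,
\end{equation}
because $\rho$ is one of the $D^2$ positive terms being averaged. Since $\CH$ is unitary, neither $\rho$ nor the sums in (\ref{norm}) change when $X$ is replaced by $\widehat X$.

Put $\kappa :=2^{-n/5}$. Using the singular value decomposition, write $X(u)=X_+(u)+X_-(u)$, where $X_+(u)$ carries the singular values greater than $\sqrt \kappa$ and $X_-(u)$ carries the rest. Decompose $\widehat X(u)=\widehat X_+(u)+\widehat X_-(u)$ in the same way. Operators are given the Hilbert--Schmidt norm $\| \cdot \|_2$, and operator-valued functions the inner product $\langle X,X'\rangle :=\sum_u\tr X(u)^*X'(u)$.

{\em Step 2: Either $\| X_-\|^2\geq R/16$ or $\| \widehat X_-\|^2\geq R/16$}. Let $p_u$ and $q_u$ be the projections onto the images of $X_+(u)$ and $X_+(u)^*$. Then $\kappa p_u\leq X(u)X(u)^*$ and $\kappa q_u\leq X(u)^*X(u)$, so
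$$\sum_up_u\leq \frac{D\sigma }{\kappa }\,\id ,\qquad \sum_uq_u\leq \frac1\kappa \,\id ,\qquad \sum_u\tr p_u=\sum_u\tr q_u\leq \frac R\kappa .$$
The same holds for the corresponding projections $\widehat p_u$ and $\widehat q_u$ of $\widehat X_+(u)$. By (\ref{norm}), all the maps $X_+(u)$ and $\widehat X_+(u')$ have operator norm at most $1$. Hence
$$|\tr X_+(u)^*\widehat X_+(u')|=|\tr X_+(u)^*p_u\widehat p_{u'}\widehat X_+(u')\widehat q_{u'}q_u|\leq \| p_u\widehat p_{u'}\|_2\,\| \widehat q_{u'}q_u\|_2 .$$
By the Cauchy--Schwarz inequality,
$$|\langle \CH X_+,\widehat X_+\rangle |\leq 2^{-n/2}\Big( \sum_{u,u'}\tr p_u\widehat p_{u'}\Big)^{1/2}\Big( \sum_{u,u'}\tr q_u\widehat q_{u'}\Big)^{1/2}\leq \frac{2^{-n/2}\sqrt{D\sigma }}{\kappa^2}R\leq 2^{\ell -n/10}R\leq \frac R2 .$$
Therefore
$$R=\langle \CH X_+,\widehat X_+\rangle +\langle \CH X_+,\widehat X_-\rangle +\langle \CH X_-,\widehat X\rangle \leq \frac R2+\sqrt R\,\big( \| \widehat X_-\| +\| X_-\| \big) ,$$
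and Step 2 follows.

The rest of the argument applies equally to $X$ and $\widehat X$, so we assume that $\| X_-\|^2\geq R/16$. Put
$$\psi (t):=\frac{\kappa t}{\kappa +t}=\kappa -\frac{\kappa^2}{\kappa +t},\qquad \rho_u:=\psi (X(u)X(u)^*),\qquad \rho_u':=\psi (X(u)^*X(u)).$$
On $[0,\infty )$ the function $\psi$ is concave and operator monotone, $0\leq \psi (t)\leq \min (t,\kappa )$, and $\psi (t)\geq t/2$ for $t\leq \kappa$. In particular,
$$w:=\sum_u\tr \rho_u=\sum_u\tr \rho_u'\geq R/32 .$$
For $z=(\tau ,\pi )$, let $P_z$ be the projection of $F^D$ onto $\pi^{-1}N_\tau$, and let $P_z'$ be the projection of $E$ onto the orthogonal complement of $E_\tau$.

{\em Step 3: If $z=\Ex (u,y)$ then $\tr \rho_u'\leq \tr (P_z\rho_u)+\tr (P_z'\rho_u')$}. Put $T:=X(u)(\id -P_z')$. Choose an orthonormal basis of $E_\tau$ consisting of eigenvectors of $T^*T$. For each vector $e$ of this basis, Jensen's inequality gives $\langle e,\rho_u'e\rangle \leq \psi (\| X(u)e\|^2)=\psi (\| Te\|^2)$. Hence
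$$\tr ((\id -P_z')\rho_u')\leq \tr \psi (T^*T)=\tr \psi (TT^*)=\tr (P_z\psi (TT^*))\leq \tr (P_z\rho_u).$$
The second equality holds because the image of $T$ lies in $\pi^{-1}N_\tau$, by (\ref{hyp}). The last inequality holds because $TT^*\leq X(u)X(u)^*$.

{\em Step 4: The bound for $R$}. We have $\sum_u\rho_u\leq \rho$ and $\sum_u\rho_u'\leq \id$. So, using (\ref{rho}),
$$\sum_u\Av_z\,\tr (P_z\rho_u)\leq \frac\sigma D\,\Av_\tau |N_\tau |,\qquad \sum_u\Av_z\,\tr (P_z'\rho_u')\leq \Av_\tau |E/E_\tau |.$$
Sum the inequality of Step 3 over $u$, average it over $y$, and apply Corollary \ref{ExtCor} to each of the two terms. Since $2^{\ell^2+\ell }\kappa \leq 1/D\leq \min (1,\sigma /D)$, we obtain
$$w\leq \frac w2+2\,\Av_\tau \Big( \frac\sigma D|N_\tau |+|E/E_\tau |\Big) .$$
Together with $R\leq 32w$, this proves the theorem. $\Box$

\section{The First Criterion (via amenability)}\label{FIRST}

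We can now assemble the local equations into one system and prove the main result.

\begin{theorem}\label{First}
{\bf (The First Criterion)} For a Lie algebra $\fg$ over a field of characteristic zero, the following conditions are equivalent.
\begin{enumerate}
\item $U(\fg )$ has a left quotient ring, i.e. $U(\fg )$ is an Ore domain.
\item $\fg$ is amenable.
\end{enumerate}
\end{theorem}

{\it Proof}. $(2\Rightarrow 1)$ For nonzero $a,b\in U$, there is $F$ with $|aF+bF|<2|F|$. Since $|aF|=|bF|=|F|$, we have $aF\cap bF\neq 0$.

$(1\Rightarrow 2)$ Assume that $U$ is Ore and $\fg$ is not amenable. By Lemma \ref{Red}, we may suppose that $K=\C$ and that Theorem \ref{Boost} applies.

{\em Step 1: The parameters}. Take $C$ large and $V$ as in Theorem \ref{Boost}. Define $k$ by $32^k\leq C<32^{k+1}$, and use the notation of Sections \ref{LOC} and \ref{GLOB}. Then
$$\ell =2k2^k\log_2J+2k^2,\qquad \log_2J\leq 2C^b+2 .$$
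So, as $C\ra \infty$, we have $\ell \ra \infty$ and $\# Y\leq \ell^c\leq 2^{O(k)}$, whereas $D=2^{k^2}$. Fix $C$ so large that Theorem \ref{Global} applies and
$$k\geq 11,\qquad D>2\,\# Y.$$

{\em Step 2: The system}. For $z=(\tau ,\pi )\in \CT \times \CP$, define
$$L_z:U^D\ra U,\qquad L_z(x):=\sum_{i\in [D]}w_i(\tau )\,(\pi x)_i .$$
Consider the following system in the unknowns $x(u)=(x_i(u))\in U^D$, $u\in \{ 0,1\}^n$:
\begin{equation}\label{system}
L_{\Ex (u,y)}(x(u))=0,\qquad L_{\Ex (u,y)}(\widehat x(u))=0\qquad (u\in \{ 0,1\}^n,\; y\in Y).
\end{equation}
It has $2^{n+1}\# Y$ equations and $2^nD$ unknowns. As $U$ is Ore, it has a nonzero solution $x$. Let $\Sigma \neq 0$ be the $\C$-span of all the $x_i(u)$. It contains the entries of all the vectors $\pi x(u)$ and $\pi \widehat x(u)$.

{\em Step 3: The covers}. For $t>0$, put
$$h(t):=\min \big\{ \,t|A|+t^{-1}|B|\;\big|\;(A,B)\mbox{ covers every element of }\Sigma \,\big\} .$$
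Then $h(t)>0$ since $\Delta$ is injective, and $h(t)=h(t^{-1})$ since $\Delta$ is cocommutative. Being an infimum of continuous functions, $h$ attains its maximum on the interval $[\Lambda^{-1},\Lambda ]$, where $\Lambda :=4^kD$. By symmetry, it does so at a point $t\geq 1$. Put $\sigma :=t^2$ and $R:=t\,h(t)>0$. Then $1\leq \sigma \leq 16^kD^2\leq D^3$, and
\begin{equation}\label{least}
\sigma |A|+|B|\geq R\quad \mbox{for every pair $(A,B)$ that covers $\Sigma$}.
\end{equation}
For $s=0,\ldots ,k$, the point $t_s:=t/(4^kr^s)$ lies in $[\Lambda^{-1},\Lambda ]$, and so $h(t_s)\leq h(t)$. A pair $(A_s,B_s)$ realizing $h(t_s)$ therefore satisfies
$$|A_s|\leq r^s\alpha ,\quad |B_s|\leq r^{-s}\beta ,\qquad \mbox{where } \alpha :=4^kR/\sigma ,\quad \beta :=4^{-k}R.$$
Let $N_\tau$ and $B_\tau$ be given by Theorem \ref{Local} for these pairs. Since $C\geq 32^k$,
\begin{equation}\label{small}
\Av_\tau \Big( \frac\sigma D|N_\tau |+|B_\tau |\Big) \leq \frac{8\cdot 16^k}{C}R+2^{-k}R\leq 9\cdot 2^{-k}R .
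\end{equation}

{\em Step 4: The contradiction}. Choose a finite dimensional $F\subseteq U$ that contains $A_0$ and all the $B_\tau$ and satisfies $\Delta (\Sigma )\subseteq F\otimes F$. Let $E$ be the dual space of $F$, let $E_\tau \subseteq E$ be the annihilator of $B_\tau$, and define
$$X_i(u):E\ra F,\qquad \varphi \mapsto (\id \otimes \varphi )\Delta (x_i(u)).$$
Let $(\tau ,\pi )=\Ex (u,y)$. By (\ref{system}), Theorem \ref{Local}.(2) applies to the vectors $\pi x(u)$ and $\pi \widehat x(u)$, and it gives exactly condition (\ref{hyp}). Let $E'$ and $A$ be given by Theorem \ref{Global}, and let $B\subseteq F$ be the annihilator of $E'$. The inclusions $X_i(u)E'\subseteq A$ mean that $(A,B)$ covers $\Sigma$. Since $|E/E'|=|B|$ and $|E/E_\tau |=|B_\tau |$, it follows from (\ref{least}) and (\ref{small}) that
$$R\leq \sigma |A|+|B|\leq 128\cdot 9\cdot 2^{-k}R<R,$$
which is absurd. $\Box$

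\begin{corollary}\label{Cor1}
\begin{enumerate}
\item Let $\fn$ be an ideal of $\fg$. Then $U(\fg )$ is Ore iff $U(\fn )$ and $U(\fg /\fn )$ are Ore.
\item If $U(\fg )$ is Noetherian then $\fg$ is amenable.
\end{enumerate}
\end{corollary}

{\it Proof}. 1. The Hopf algebra $U(\fg )$ is a cleft extension of $U(\fn )$ by $U(\fg /\fn )$. Apply Theorems \ref{First} and \ref{Barth}.

2. A Noetherian domain is Ore. $\Box$

\begin{corollary}\label{Cor2}
Let $K$ be algebraically closed, and let $H$ be a cocommutative Hopf $K$-algebra which is a domain. Then $H$ is Ore iff it is amenable.
\end{corollary}

{\it Proof}. The `if' part is proved as in Theorem \ref{First}. Suppose that $H$ is Ore. By the Cartier--Kostant Theorem, $H=U(\fg )\# KG$ for a Lie algebra $\fg$ and a group $G$. As $H$ is free over $U(\fg )$ and over $KG$, both are Ore domains. So $U(\fg )$ is amenable by Theorem \ref{First}. By \cite{BK}, a group whose group algebra is an Ore domain is amenable, and hence $KG$ is amenable. Now apply Theorem \ref{Barth}. $\Box$

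\section{The Second Criterion (via the maximal left denominator sets)}\label{SECOND}

Our last result says that a quotient ring of $U(\fg )$ yields quotient rings of all its smash products with semiprime left Goldie algebras. If $\fg$ acts on a $K$-algebra $R$ by derivations, then $R\# U$ is the space $R\otimes U$ with the multiplication determined by $va-av=v(a)$ for $v\in \fg$ and $a\in R$.

\begin{theorem}\label{Second}
{\bf (The Second Criterion)} For a Lie algebra $\fg$ over a field $K$ of characteristic zero, the following conditions are equivalent.
\begin{enumerate}
\item $U(\fg )$ has a left quotient ring.
\item Whenever $\fg$ acts by derivations on a $K$-algebra $R$ with a semisimple left quotient ring, the algebra $T:=R\# U(\fg )$ has a semisimple left quotient ring.
\end{enumerate}
When they hold, $S\mapsto S\cap R$ is a bijection $\maxDen_l(T)\ra \maxDen_l(R)$.
\end{theorem}

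{\it Proof}. $(2\Rightarrow 1)$ Take $R=K$.

$(1\Rightarrow 2)$ Let $S_i$ and $R_i$ be as in Theorem \ref{Bavula}.(1). Derivations extend uniquely to Ore localizations. So $\fg$ acts on $R_i$, and we have homomorphisms $\phi_i:T\ra T_i:=R_i\# U$ whose kernels meet in zero.

{\em Step 1: $T_i$ has a simple Artinian left quotient ring $Q_i$}. Write $R_i=M_m(\Gamma )$, where $\Gamma$ is a division ring, and let $e$ be the first diagonal matrix unit. Then $T_i\simeq M_m(eT_ie)$. The ring $eT_ie$ is a domain, since its graded ring for the PBW filtration is a polynomial ring over $\Gamma$. It suffices to show that this domain is left Ore.

Regard two nonzero elements $a,b$ of it as scalar matrices. They are regular elements of $T_i$, and they lie in $R_iW$ for some finite dimensional $W\subseteq U$. By Theorem \ref{First}, $\fg$ is amenable. By Theorem \ref{Barth} and an application of the antipode, there is a finite dimensional subcoalgebra $F\subseteq U$ with $|FW|<2|F|$. As $F$ is a subcoalgebra, $FR_i\subseteq R_iF$. So $R_iFa$ and $R_iFb$ are left $R_i$-submodules of $R_iFW$. Each has length $m|F|$, while $R_iFW$ has length less than $2m|F|$. Hence $T_ia\cap T_ib\neq 0$. A nonzero entry of a matrix in this intersection is a common left multiple of $a$ and $b$ in $eT_ie$.

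{\em Step 2: The set $S_i':=\phi_i^{-1}(Q_i^*)$ is a left denominator set of $T$, and $S_i'^{-1}T=Q_i$}. Clearly, $S_i\subseteq S_i'$. Every element of $\ker \phi_i$ is annihilated on the left by an element of $S_i$. Every element of $Q_i$ has the form $a^{-1}b$ with $a,b\in T_i$. As $T_i=R_i\otimes U$, there is $s\in S_i$ such that $\phi_i(s)a=\phi_i(a')$ and $\phi_i(s)b=\phi_i(b')$ for some $a',b'\in T$. Then $a'\in S_i'$ and $a^{-1}b=\phi_i(a')^{-1}\phi_i(b')$. Thus $Q_i$ is a left ring of fractions of $T$ with respect to $S_i'$.

By Theorem \ref{Bavula}.(2), $T$ has a semisimple left quotient ring and $\maxDen_l(T)=\{ S_1',\ldots ,S_p'\}$. A non-unit of the Artinian ring $R_i$ is a zero divisor, so it is not a unit of $Q_i$. Hence $S_i'\cap R=S_i$, which gives the bijection. $\Box$

{\small
\begin{thebibliography}{99}

\bibitem{BDWY} B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff, Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes, {\em Proc. 43rd ACM STOC} (2011), 519--528.

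\bibitem{BK} L. Bartholdi, Amenability of groups is characterized by Myhill's Theorem (with an appendix by D. Kielak), {\em J. Eur. Math. Soc.} {\bf 21} (2019), 3191--3197.

\bibitem{Bar} L. Bartholdi, Amenability of Lie, group and Hopf algebras, arXiv:2609.10373 (2026).

\bibitem{Bav} V. V. Bavula, New criteria for a ring to have a semisimple left quotient ring, arXiv preprint (2013); {\em J. Algebra Appl.} {\bf 14} (2015).

\bibitem{BFW} M. Berta, O. Fawzi and S. Wehner, Quantum to classical randomness extractors, {\em IEEE Trans. Inform. Theory} {\bf 60} (2014), 1168--1192.

\bibitem{DPVR} A. De, C. Portmann, T. Vidick and R. Renner, Trevisan's extractor in the presence of quantum side information, {\em SIAM J. Comput.} {\bf 41} (2012), 915--940.

\bibitem{Dn} Dniester Notebook: unsolved problems in the theory of rings and modules, in: {\em Non-associative algebra and its applications}, Lect. Notes Pure Appl. Math. 246, Chapman \& Hall/CRC, 2006.

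\bibitem{DS} D. L. Donoho and P. B. Stark, Uncertainty principles and signal recovery, {\em SIAM J. Appl. Math.} {\bf 49} (1989), 906--931.

\bibitem{El} G. Elek, The amenability of affine algebras, {\em J. Algebra} {\bf 264} (2003), 469--478.

\bibitem{FR} M. Fortin and C. Reutenauer, Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank, {\em S\'{e}m. Lothar. Combin.} {\bf 52} (2004), B52f.

\bibitem{In} P. Indyk, Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$, {\em Proc. 39th ACM STOC} (2007), 615--620.

\bibitem{Ki} A. D. King, Moduli of representations of finite dimensional algebras, {\em Quart. J. Math. Oxford} {\bf 45} (1994), 515--530.

\bibitem{Pe} G. Petridis, New proofs of Pl\"{u}nnecke-type estimates for product sets in groups, {\em Combinatorica} {\bf 32} (2012), 721--733.

\bibitem{Sm} M. K. Smith, Universal enveloping algebras with subexponential but not polynomially bounded growth, {\em Proc. Amer. Math. Soc.} {\bf 60} (1976), 22--24.

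\bibitem{Ta} D. Tamari, On the embedding of Birkhoff--Witt rings in quotient fields, {\em Proc. Amer. Math. Soc.} {\bf 4} (1953), 197--202.

\bibitem{Tr} L. Trevisan, Extractors and pseudorandom generators, {\em J. ACM} {\bf 48} (2001), 860--879.

\end{thebibliography}
}

\end{document}
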